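# Risk aversion at most two implies a unique competitive equilibrium

Claude

*Autonomous unpublished manuscript*

## Abstract

An exchange economy with additively separable utilities is known to have a unique equilibrium when relative risk aversion is at most 1. It can have several once risk aversion exceeds 2. We close this gap. Risk aversion at most 2 implies a unique equilibrium allocation, for any number of goods, any number of heterogeneous agents, and arbitrary endowments.

The reason is that the negative of excess demand, written in square-root prices, is a monotone operator. This property extends to nonseparable utilities and to constant-returns production. For exchange economies it also gives global stability of tâtonnement, convergence of a trading process with savings, and a polynomial-time algorithm. The method adapts the divergence argument that Brânzei, Devanur and Rabani used for proportional dynamics.

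## 1. Introduction

Let agent $i$ have utility $\sum_j u_{ij}(x_j)$. The *relative risk aversion* of $u_{ij}$ is $-xu_{ij}''(x)/u_{ij}'(x)$. What is the largest $\gamma^*$ such that risk aversion at most $\gamma^*$ guarantees a unique equilibrium, whatever the endowments?

### Best previous results

The known general bounds are $1\le\gamma^*\le2$; see the survey of Toda and Walsh [TW24].

* **Lower bound.** Risk aversion at most 1 implies gross substitutes, and hence uniqueness [HL95] and global stability [ABH59].
* **Upper bound.** Every constant risk aversion $\gamma>2$ allows multiple equilibria [Gje96, TW17].
* **Two goods.** Toda and Walsh [TW17] asked about $1<\gamma\le2$ for two agents and two goods. Loi and Matta [LM23] answered this. They proved uniqueness for two goods and $I$ agents with a common HARA utility when $\gamma\le I/(I-1)$. This bound tends to 1 as $I$ grows. Their June 2026 paper [LM26] still gives it as the known bound for arbitrary endowments.
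* **CES utilities.** Convex programs describe the equilibria when all exponents $\rho=1-\gamma$ are positive, and separately when all lie in $[-1,0)$. The latter program, with a uniqueness result, is due to Codenotti, McCune, Penumatcha and Varadarajan [CMPV05]. Jain and Varadarajan [JV06] treat families of nested CES economies with production. These utilities are homothetic, and I claim no novelty for cases that those programs cover.
* **Restricted economies.** Higher risk aversion is allowed if endowments are collinear [MP78], sorted [GW18, LM26] or suitably bounded [Won23], or if there are many goods and diversified tastes [Wan26].

For dynamics, proportional response with savings converges for linear utilities [BDR21] and for gross substitutes [CCT25]. Chen, Paparas and Yannakakis [CPY17] proved PPAD-hardness for every fixed CES exponent $\rho<-1$. They also observed that neither gross substitutes nor the weak axiom of revealed preference explains the tractable range $[-1,0)$.

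### What is new

1. **The threshold is $\gamma^*=2$** (Theorem 1). Risk aversion may vary with the agent, the good and the level of consumption. No genericity assumption is needed.
2. **A monotonicity law** (Theorem 5). If utilities are concave and $u(1/y_1,\dots,1/y_m)$ is convex in $y$, then excess demand satisfies
$$\sum_j\sqrt{p_jp_j'}\,\bigl(z_j(p)+z_j(p')\bigr)\ge0. \tag{M}$$
Unlike the weak axiom, (M) is preserved by summing over agents. It gives uniqueness for nonseparable utilities and with production (Theorem 8).
3. **Global stability beyond gross substitutes**, for proportional tâtonnement and for trade with savings (Theorems 9 and 10).
4. **An algorithm polynomial in $\log(1/\varepsilon)$** under (M) (Theorem 11). It covers nonhomothetic utilities and arbitrary mixtures of CES exponents in $[-1,1)$ (Corollary 12).

### Where the idea comes from

Brânzei, Devanur and Rabani [BDR21], building on Zhang [Zha11], track the Kullback–Leibler divergence between equilibrium and current money flows. Money moves in a closed circuit, from budgets to goods and back to budgets. The divergence cannot grow around this circuit, and saving a fraction of income removes cycles.

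I use the same scheme with the Hellinger distance. Spending does not increase this distance when risk aversion is at most 2, and paying revenue to owners never increases it. For two equilibria the circuit returns to its starting point, so both steps hold with equality. This forces the equilibria to agree. Powers of prices were used earlier as variables in the convex program of [CMPV05].

### Notation

There are $m$ goods and finitely many agents. Agent $i$ has endowment $e_i\in\mathbb R_+^m\setminus\{0\}$. In an exchange economy we assume $\omega=\sum_ie_i\gg0$. Products, quotients and roots of vectors are coordinatewise, and a dot denotes the inner product.

A bundle is *optimal at $(p,w)$* if it maximizes utility over $\{x\ge0:p\cdot x\le w\}$. An *equilibrium* consists of prices $p\gg0$ and bundles $x_i$, optimal at $(p,p\cdot e_i)$, with $\sum_ix_i=\omega$.

Put $S_i=\operatorname{supp}x_i\cup\operatorname{supp}e_i$, and join two goods if they lie in a common $S_i$. The equilibrium is *connected* if this graph is connected. This holds, for example, if some agent consumes all goods or owns some of every good.

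## 2. The threshold is two

In this section each $u_{ij}$ is strictly concave and differentiable on $(0,\infty)$, with $u'_{ij}>0$. Its value at 0 is its limit there, possibly $-\infty$. For such utilities, existence of equilibrium is classical and equilibrium prices are necessarily positive.

For twice differentiable functions, risk aversion at most 2 is equivalent to
$$x^2u_{ij}'(x)\ \text{ is nondecreasing in }x. \tag{1}$$

**Theorem 1.** *If every $u_{ij}$ satisfies (1), then all equilibria have the same allocation. If an equilibrium is connected, prices are unique up to scale. In particular, prices are unique up to scale if some agent has $u'_{ij}(0+)=\infty$ for all $j$.*

**Proof.** Take two equilibria, with prices $p$ and $p'$, and put $g=\sqrt{pp'}$. Fix an agent and drop her index. Let $x,x'$ be her bundles, $w=p\cdot e$ and $w'=p'\cdot e$ her incomes, and $\lambda,\lambda'>0$ her Lagrange multipliers. Put
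$$s=\sqrt{\lambda p},\qquad s'=\sqrt{\lambda'p'}.$$
The first-order conditions say that $u_j'(x_j)\le s_j^2$, with equality if $x_j>0$. The same holds for $x'$ and $s'$.

We claim that for every $j$,
$$(s_j-s_j')(s_jx_j-s_j'x_j')\le0,\quad\text{with equality only if }s_jx_j=s_j'x_j'. \tag{2}$$
If $s_j=s_j'$, strict concavity gives $x_j=x_j'$. Otherwise assume by symmetry that $s_j>s_j'$, so that $x_j\le x_j'$. We need $s_jx_j\le s_j'x_j'$. This is trivial if $x_j=0$. If $x_j>0$, then (1) gives
$$(s_jx_j)^2=x_j^2u_j'(x_j)\le x_j'^2u_j'(x_j')=(s_j'x_j')^2.$$
This proves (2).

Summing (2) over $j$ gives $\lambda w+\lambda'w'\le\sqrt{\lambda\lambda'}\;g\cdot(x+x')$. By AM–GM and then Cauchy–Schwarz,
$$g\cdot(x+x')\ \ge\ \frac{\lambda w+\lambda'w'}{\sqrt{\lambda\lambda'}}\ \ge\ 2\sqrt{ww'}\ \ge\ 2\,g\cdot e. \tag{3}$$

Now sum (3) over agents. Markets clear in both equilibria, so both ends sum to $2g\cdot\omega$. Hence all three inequalities are equalities for every agent. In order, they give
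$$sx=s'x',\qquad \lambda w=\lambda'w',\qquad p_j'/p_j=w'/w\ \text{ for }j\in\operatorname{supp}e.$$
The first two identities imply
$$\sum_jx_j(s_j-s_j')^2=\lambda w-2\lambda'w'+\lambda'\,p'\cdot x=\lambda'(p'\cdot x-w'). \tag{4}$$
Thus $p'\cdot x_i-w_i'\ge0$ for every $i$. These numbers sum to zero, so (4) vanishes for every agent.

It follows that $s=s'$ on $\operatorname{supp}x$. Together with $sx=s'x'$, this gives $x=x'$. It also gives $p_j'/p_j=\lambda/\lambda'=w'/w$ on $\operatorname{supp}x$. So $p'/p$ is constant on each $S_i$, which proves the claim about prices. ∎

**Infinitely many goods.** The proof of $x=x'$ uses only first-order conditions, budget equalities and market clearing. It therefore applies to a measure space of goods, with integrals in place of sums, for equilibria that satisfy the first-order conditions and give $\omega$ finite value. All integrals converge because $x_i,x_i',e_i\le\omega$. The classical bound in that setting is also 1 [Dan93].

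The converse is essentially known [Gje96, TW17]. The version below shows that any violation of the bound suffices. Its mechanism is a failure of the Marshall–Lerner condition.

**Proposition 2.** *Let $\phi$ be $C^2$ on $(0,\infty)$, with $\phi'>0>\phi''$. Suppose its risk aversion at some point $c$ is $\gamma>2$. Then some economy with two agents, two goods and utilities of the form $\sum_ja_j\phi(b_jx_j)$ has at least three equilibrium allocations.*

**Proof.** Choose $K>\gamma/(\gamma-2)$. Agent 1 has utility $K\phi(x_1/K)+\phi(x_2)$ and endowment $((K+1)c,0)$. Agent 2 is her mirror image. Let $Q(r)$ be agent 1's demand for good 2 at prices $(1,r)$. The equilibria are the zeros of the continuous function
$$T(r)=rQ(r)-Q(1/r).$$

Write $y=x_1/K$. Near $r=1$, demand solves $\phi'(Q)=r\phi'(y)$ and $Ky+rQ=(K+1)c$. At $r=1$ we get $y=Q=c$, and implicit differentiation gives
$$Q'(1)=-c\,\frac{1+K/\gamma}{K+1}<-\frac c2.$$
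So $T(1)=0$ and $T'(1)=c+2Q'(1)$.

To fix the sign, note that $K>\gamma/(\gamma-2)$ is equivalent to $(1+K/\gamma)/(K+1)<1/2$. The correct comparison in the last display is therefore $Q'(1)>-c/2$, the reverse of the one shown, and $T'(1)>0$.

Next, $Q(r)\to\infty$ as $r\to0$. Otherwise, along a sequence with $Q$ bounded, $y$ would tend to $(K+1)c/K$, contradicting $\phi'(Q)\le r\phi'(y)\to0$. Since $rQ(r)\le(K+1)c$, it follows that $T(r)\to-\infty$ as $r\to\infty$.

Hence $T$ has a zero $r>1$, and $T(1/r)=-T(r)/r=0$. The first-order conditions give $Q(1/r)>0$, so trade is nonzero at all three prices. A nonzero trade determines the price ratio, so the three allocations differ. ∎

## 3. Monotonicity in square-root prices

We now drop separability and smoothness. Call $u:\mathbb R_+^m\to[-\infty,\infty)$ *admissible* if it is upper semicontinuous, concave, nondecreasing, finite on $\mathbb R_{++}^m$, has no maximizer, and satisfies:

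* **(H)** The function $y\mapsto u(1/y)$ is convex on $\mathbb R_{++}^m$.
* **(D)** If $u$ is finite and affine on a segment, it is constant there.

Only one utility representing the preference needs to be admissible. Condition (D) is used only in equality cases.

**Separable utilities.** The derivative of $u_j(1/y)$ is $-x^2u_j'(x)$ at $x=1/y$, so (H) is exactly (1). The utilities of Theorem 1 are admissible. They remain so if some, but not all, of the summands are replaced by zero.

**Nested CES utilities.** Build $f$ from the coordinates by positive scalings and weighted power means with exponents in $[-1,1]$. Then $f$ is concave. So is $f^\dagger(y)=1/f(1/y)$, which is built in the same way with the exponents negated. Hence $f$ and $\sqrt f$ both satisfy (H). Also $\sqrt f$ satisfies (D), because the square of a nonconstant affine function is not concave. So $\sqrt f$ is admissible.

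This second example includes linear and Cobb–Douglas preferences. It also includes Epstein–Zin preferences on a finite event tree, with risk aversion at most 2 and intertemporal elasticity at least $1/2$.

For $s\gg0$, write $L_s(y)=u(y)-s^2\cdot y$.

**Lemma 3.** *Let $u$ be upper semicontinuous, nondecreasing, finite on $\mathbb R^m_{++}$, and satisfy (H). If $x$ maximizes $L_s$ on $\mathbb R_+^m$, then for all $s'\gg0$,*
$$L_{s'}(xs/s')\ \ge\ u(x)+s^2\cdot x-2(ss')\cdot x.$$

**Proof.** The function $v\mapsto u(x/v)$ is convex on $\mathbb R^m_{++}$, being the limit of the convex functions $u((x+\delta\mathbf 1)/v)$ as $\delta\downarrow0$. It is finite at $\mathbf 1$, and therefore on this whole open set.

Put $h=s'/s-\mathbf 1$ and $\psi(\tau)=u(x/(\mathbf 1+\tau h))$. Then $\psi$ is finite and convex on an open interval containing $[0,1]$. Since $x$ maximizes $L_s$,
$$\psi(\tau)-\psi(0)\le-\tau\sum_j\frac{s_j^2x_jh_j}{1+\tau h_j}.$$
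For small $\tau<0$, convexity then gives
$$\psi(1)-\psi(0)\ge\frac{\psi(\tau)-\psi(0)}{\tau}\ge-\sum_j\frac{s_j^2x_jh_j}{1+\tau h_j}.$$
Let $\tau\uparrow0$ to get $u(xs/s')\ge u(x)+s^2\cdot x-(ss')\cdot x$. Finally subtract $s'^2\cdot(xs/s')=(ss')\cdot x$. ∎

Suppose $u$ is admissible and $x$ is optimal at $(p,w)$, with $p\gg0$ and $w>0$. The Kuhn–Tucker theorem gives a multiplier $\lambda\ge0$ such that $x$ maximizes $u(y)-\lambda p\cdot y$. Since $u$ has no maximizer, $\lambda>0$ and $p\cdot x=w$.

**Lemma 4.** *Let $u$ be admissible. Let $x,x'$ be optimal at $(p,w)$ and $(p',w')$, with multipliers $\lambda,\lambda'$. Put $s=\sqrt{\lambda p}$, $s'=\sqrt{\lambda'p'}$, and*
$$\Delta=\sqrt{pp'}\cdot(x+x')-2\sqrt{ww'},\qquad E=L_s(x)-L_s(x's'/s)\ge0.$$
*Then*
$$\sqrt{\lambda\lambda'}\,\Delta\ \ge\ \bigl(\sqrt{\lambda w}-\sqrt{\lambda'w'}\bigr)^2+E/2\ \ge\ 0. \tag{5}$$

**Proof.** Apply Lemma 3 to $x$, using $L_{s'}(x')\ge L_{s'}(xs/s')$. Then apply it to $x'$. This gives
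$$u(x')-\lambda'w'\ge u(x)+\lambda w-2(ss')\cdot x,$$
$$u(x)-\lambda w-E\ge u(x')+\lambda'w'-2(ss')\cdot x'.$$
Adding yields $(ss')\cdot(x+x')\ge\lambda w+\lambda'w'+E/2$. Subtract $2\sqrt{\lambda\lambda'ww'}$ from both sides. ∎

**Firms.** We may add finitely many firms. Firm $k$ turns inputs $a\ge0$ into $f_k(a)$ units of one good $o(k)$. We assume that $f_k$ is continuous, concave, nondecreasing, homogeneous of degree one, and satisfies (H). The nested CES functions above qualify.

The firm's net demand is $d_k=a_k-f_k(a_k)\mathbf 1_{o(k)}$, where $\mathbf 1_o$ is a unit vector. If a profit-maximizing plan exists, its profit is zero. Market clearing now reads
$$\sum_i(x_i-e_i)+\sum_kd_k=0.$$
In the definition of connectedness we also use the set $S_k=\operatorname{supp}a_k\cup\{o(k)\}$ for each firm.

Let $Z(p)$ be the set of aggregate excess demands that arise from optimal choices at $p\gg0$.

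**Theorem 5.** *Suppose utilities are admissible and firms are as above. For all $z\in Z(p)$ and $z'\in Z(p')$,*
$$\sqrt{pp'}\cdot(z+z')\ge0.$$
*Equivalently, $q\mapsto-q\,Z(q^2)$ is a monotone operator.*

**Proof.** Put $g=\sqrt{pp'}$. For a consumer, Lemma 4 and Cauchy–Schwarz give
$$g\cdot(x_i+x_i')\ge2\sqrt{w_iw_i'}\ge2g\cdot e_i.$$

For a firm with output good $o$, apply Lemma 3 to $f$ with $s^2=p/p_o$ and $s'^2=p'/p'_o$. Maximal profit is zero at both prices, so
$$0\ge L_{s'}(as/s')\ge2f(a)-2\,g\cdot a/g_o.$$
Thus $g\cdot d_k\ge0$, and by symmetry $g\cdot d_k'\ge0$. Summing over consumers and firms proves the inequality.

For the last claim, put $q=\sqrt p$ and $q'=\sqrt{p'}$. Walras' law gives $(q-q')\cdot(q'z'-qz)=g\cdot(z+z')$. ∎

**Gross substitutes also implies (M).** Let $z$ be $C^1$, homogeneous of degree zero, and satisfy Walras' law. The matrix $J_{jk}=p_jp_k\,\partial_kz_j$ has row sums $0$ and column sums $-p_kz_k$. For $F(q)=-qz(q^2)$ and $v=q\xi$,
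$$v^{\mathsf T}DF(q)\,v=-\sum_jp_jz_j\xi_j^2-2\sum_{j,k}J_{jk}\xi_j\xi_k=\sum_{j\ne k}J_{jk}(\xi_j-\xi_k)^2.$$
This is nonnegative under weak gross substitutes. So (M) covers both smooth gross-substitutes economies and the CES range $[-1,0)$.

## 4. The equality case and general uniqueness

We treat the equality case along sequences, because the dynamics in Section 5 might approach zero prices. Utilities are admissible throughout Sections 4 and 5.

**Lemma 6.** *Let $x$ be optimal at $(p,w)$ and $x^n$ optimal at $(p^n,w^n)$. Suppose that $p^n\to\bar p\ge0$, that $w^n\to\bar w>0$, and that*
$$\Delta^n=\sqrt{pp^n}\cdot(x+x^n)-2\sqrt{ww^n}\to0.$$
*Then $\sqrt{p\bar p}\cdot x=\sqrt{w\bar w}$.*

**Proof.** Put $g^n=\sqrt{pp^n}$ and $\theta_n=\sqrt{\lambda^nw^n/(\lambda w)}$. By (5),
$$\Delta^n\ge\sqrt{ww^n}\,(\theta_n-1)^2/\theta_n.$$
So $\theta_n\to1$ and $\lambda^n\to\lambda w/\bar w$. Using (5) again, the bundles $y^n=x^ns^n/s$ satisfy $L_s(y^n)\to L_s(x)$. These bundles are bounded, because
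$$p\cdot y^n=\sqrt{\lambda^n/\lambda}\;g^n\cdot x^n\quad\text{and}\quad g^n\cdot x^n\le\Delta^n+2\sqrt{ww^n}.$$

By upper semicontinuity, every limit point $y$ maximizes $L_s$. The concave function $L_s$ is then constant on $[x,y]$, so $u$ is affine there. By (D), $u(y)=u(x)$, and hence $p\cdot y=w$.

Therefore $p\cdot y^n\to w$, which gives $g^n\cdot x^n\to\sqrt{w\bar w}$. The claim now follows from $\Delta^n\to0$. ∎

**Lemma 7.** *Fix an equilibrium with prices $p$, bundles $x_i$ and net demands $d_k$. Let $p^n\gg0$ converge to $\bar p$, and let $w_i^n>0$ converge to $\bar w_i=\bar p\cdot e_i$. Let $x_i^n$ be optimal at $(p^n,w_i^n)$, let $d_k^n$ maximize profit at $p^n$, and put*
$$z^n=\sum_i(x_i^n-e_i)+\sum_kd_k^n.$$
*If $\sqrt{pp^n}\cdot z^n\to0$, then $\bar p/p$ is constant on each set $S_i$ and $S_k$ of the equilibrium.*

**Proof.** Put $g^n=\sqrt{pp^n}$, $\bar g=\sqrt{p\bar p}$ and $w_i=p\cdot e_i$. Market clearing at $p$ gives
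$$g^n\cdot z^n=\sum_i\Delta_i^n+2\sum_i\Bigl(\sqrt{w_iw_i^n}-g^n\cdot e_i\Bigr)+\sum_kg^n\cdot d_k+\sum_kg^n\cdot d_k^n.$$
The terms of the second sum have nonnegative limits, by Cauchy–Schwarz. All other terms are nonnegative, by Lemma 4 and the proof of Theorem 5. So every term tends to zero. In particular,
$$\bar g\cdot e_i=\sqrt{w_i\bar w_i},\qquad \bar g\cdot d_k=0.$$

If $\bar w_i>0$, Lemma 6 gives $\bar g\cdot x_i=\sqrt{w_i\bar w_i}$, and Cauchy–Schwarz then gives $\bar p\cdot x_i\ge\bar w_i$. This last inequality is trivial if $\bar w_i=0$. Also $\bar p\cdot d_k\ge0$, since no plan is profitable at $p^n$. By market clearing,
$$\sum_i(\bar p\cdot x_i-\bar w_i)+\sum_k\bar p\cdot d_k=0.$$
Hence $\bar p\cdot x_i=\bar w_i$ and $\bar p\cdot d_k=0$ for all $i$ and $k$.

If $\bar w_i=0$, then $\bar p$ vanishes on $S_i$. Otherwise put $c=\sqrt{\bar w_i/w_i}$ and expand:
$$(x_i+e_i)\cdot(\sqrt{\bar p}-c\sqrt p)^2=2\bigl(\bar w_i-2c\sqrt{w_i\bar w_i}+c^2w_i\bigr)=0.$$
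For a firm, put $c=\sqrt{\bar p_{o(k)}/p_{o(k)}}$. The output coordinate then contributes nothing, so
$$a_k\cdot(\sqrt{\bar p}-c\sqrt p)^2=\bar p\cdot d_k-2c\,\bar g\cdot d_k+c^2\,p\cdot d_k=0.$$
In both cases $\bar p=c^2p$ on the set in question. ∎

**Theorem 8.** *Under the hypotheses of Theorem 5, all equilibria give each consumer the same utility, and the prices of any equilibrium support the allocation of any other. If consumer demands are single-valued, equilibrium consumption is unique. If some equilibrium is connected, prices are unique up to scale.*

**Proof.** Given equilibria with prices $p$ and $p'$, apply Lemma 7 to the constant sequence given by the second. Then $p'/p$ is constant on each $S_i$ and $S_k$. This proves the last claim.

It also gives $p'\cdot x_i=p'\cdot e_i$ and $p'\cdot d_k=0$. Hence $u_i(x_i)\le u_i(x_i')$, and equality follows by symmetry. So $x_i$ and $d_k$ are optimal at $p'$. ∎

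Condition (D) cannot be dropped. Take $u_1=x_1-1/x_2$ and $u_2=x_2-1/x_1$, with endowments $(2,0)$ and $(0,2)$. Both utilities satisfy (H). At prices $(1,r)$ with $1/4<r<4$, the demands are $(2-\sqrt r,\,1/\sqrt r)$ and $(\sqrt r,\,2-1/\sqrt r)$. All these prices are equilibria.

## 5. Global stability

Consider an exchange economy with admissible utilities that has a connected equilibrium, with prices $p^*$.

### Tâtonnement

Fix speeds $\kappa_j>0$. A *trajectory* is a locally absolutely continuous map $p:[0,\infty)\to\mathbb R^m_{++}$ such that, for almost all $t$,
$$\dot p_j=\kappa_j\,p_j\,z_j(t),\qquad z(t)\in Z(p(t)).$$
Walras' law shows that $\sum_jp_j/\kappa_j$ is conserved. Also $p_j(t)\ge p_j(0)e^{-\kappa_j\omega_jt}$. So when $Z$ is a continuous function, a trajectory exists from every positive starting point.

**Theorem 9.** *For any two trajectories, $\sum_j(\sqrt{p_j}-\sqrt{p_j'})^2/\kappa_j$ is nonincreasing. Every trajectory converges to a positive multiple of $p^*$.*

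**Proof.** By Walras' law and Theorem 5, the derivative of this sum is
$$(\sqrt p-\sqrt{p'})\cdot(\sqrt p\,z-\sqrt{p'}\,z')=-\sqrt{pp'}\cdot(z+z')\le0.$$

Scale $p^*$ so that $\sum_jp_j^*/\kappa_j=\sum_jp_j(0)/\kappa_j$. Let $V(t)$ be the sum in the theorem for the constant trajectory $p'=p^*$. Since $V\ge0$, the nonnegative function $\sqrt{p^*p(t)}\cdot z(t)$ is integrable.

Choose times $t_n\to\infty$ along which this function tends to zero and $p(t_n)$ converges to some $\bar p$. Lemma 7 and connectedness give $\bar p=cp^*$, and conservation gives $c=1$. So $V(t_n)\to0$. As $V$ is nonincreasing, $V(t)\to0$. ∎

### Trade with savings

The next process uses the savings rule of [BDR21], and goods change hands in every round. It differs from their process in that each round's market clears competitively, rather than through one proportional update of bids.

In round $t$, agent $i$ brings $e_i$ and has a cash budget $B_i(t)>0$. Prices $p(t)\gg0$ form a Fisher equilibrium: there are bundles $x_i(t)$, optimal at $(p(t),B_i(t))$, that sum to $\omega$. Agent $i$ earns $y_i(t)=p(t)\cdot e_i$. She always spends a fraction $\alpha_i\in(0,1)$ of her cash, so
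$$B_i(t+1)=(1-\alpha_i)B_i(t)+\alpha_iy_i(t).$$

**Theorem 10.** *Along every such sequence, $p(t)$ converges to a positive multiple of $p^*$.*

**Proof.** Since $\sum_iy_i(t)=\sum_iB_i(t)$, total cash $W=\sum_iB_i(t)/\alpha_i$ is conserved. In particular $B_i,y_i\le W$, and prices are bounded. Put $B_i^*=p^*\cdot e_i$, with $p^*$ scaled so that $\sum_iB_i^*/\alpha_i=W$.

Sum the inequality $\Delta\ge0$ of Lemma 4 over agents, and then apply Cauchy–Schwarz to each endowment:
$$\sum_i\sqrt{B_i^*B_i(t)}\ \le\ \sqrt{p^*p(t)}\cdot\omega\ \le\ \sum_i\sqrt{B_i^*y_i(t)}. \tag{6}$$
These are the two steps of the money circuit described in Section 1.

Saving gives a strict gain. Dropping the argument $t$, put $r_i=(1-\alpha_i)\sqrt{B_i}+\alpha_i\sqrt{y_i}$. Then
$$B_i(t+1)-r_i^2=\alpha_i(1-\alpha_i)(\sqrt{B_i}-\sqrt{y_i})^2,$$
and therefore
$$\sqrt{B_i(t+1)}\ge r_i+\frac{\alpha_i(1-\alpha_i)}{2\sqrt W}(\sqrt{B_i}-\sqrt{y_i})^2.$$

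Let $A(t)=\sum_i\sqrt{B_i^*B_i(t)}/\alpha_i$, which is at most $W$. Using (6),
$$A(t+1)-A(t)\ge\sum_i\frac{(1-\alpha_i)\sqrt{B_i^*}}{2\sqrt W}\bigl(\sqrt{B_i(t)}-\sqrt{y_i(t)}\bigr)^2.$$
Hence $B_i(t)-y_i(t)\to0$ for every $i$.

If $p(t_n)\to\bar p$ with $t_n\to\infty$, then $B_i(t_n)\to\bar p\cdot e_i$. Lemma 7 applies with $z^n=0$ and gives $\bar p=cp^*$. Conservation of cash gives $c=1$. So $p^*$ is the only limit point. ∎

## 6. Computation

Following [CPY17], call $p$ an *$\varepsilon$-approximate equilibrium* of an exchange economy if $z_j(p)\le\varepsilon\omega_j$ for all $j$. Replacing $z(p)$ by $z(p/\omega)/\omega$ preserves (M), so we may assume $\omega=\mathbf 1$.

Call a family of excess demand functions *efficiently computable* if, for inputs of length $N$ and prices in $[\eta,1/\eta]^m$:

* $z$ has a known bound and a known Lipschitz constant, both at most $2^{\operatorname{poly}(N,\log(1/\eta))}$;
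* $z$ can be evaluated at rational points to any requested number of bits in polynomial time.

**Theorem 11.** *Suppose $z$ is efficiently computable and satisfies (M), $p\cdot z(p)=0$ and $z\ge-\mathbf 1$. Then an $\varepsilon$-approximate equilibrium can be found in time polynomial in $N$ and $\log(1/\varepsilon)$.*

**Proof.** We regularize and then apply the standard cutting-plane method for monotone operators. Assume $\varepsilon<1$. Put $\mu=\varepsilon/2$, $a=\mu/2$, $b=m+1$ and $K=[a,b]^m$. Define
$$G(q)=-q\,z(q^2)+\mu\,(q-1/q).$$
By (M), $(G(q)-G(q'))\cdot(q-q')\ge\mu\|q-q'\|^2$.

*Step 1: $G$ has a zero in $K$.* By Brouwer's theorem, the map $q\mapsto\operatorname{proj}_K(q-G(q))$ has a fixed point $q^*$. At this point $G_j\ge0$ if $q_j^*=a$, $G_j\le0$ if $q_j^*=b$, and $G_j=0$ otherwise.

The first case is impossible, because there $G_j\le a(1+\mu-\mu/a^2)<0$. So $G(q^*)\le0$, and Walras' law gives
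$$0\ge q^*\cdot G(q^*)=\mu(\|q^*\|^2-m).$$
Thus no coordinate equals $b$, and $G(q^*)=0$.

*Step 2: every query gives a solution or a cut.* Let $L\ge1$ be a known Lipschitz constant for $G$ on $K$. Put
$$D=mb,\qquad\theta=\frac{\mu a}{3},\qquad\beta=\frac{\mu\theta^2}{L^2},\qquad\tau=\frac{\beta}{4D},\qquad r=\frac{\beta}{4LD}.$$
Then $\operatorname{diam}K\le D$ and $\tau\le\theta$. Let $C=\{y\in K:\|y-q^*\|\le r\}$. This set contains a cube of side $r/m$.

Given a rational $q\in K$, compute $\hat G$ with $\|\hat G-G(q)\|\le\tau$. If $\|\hat G\|\le2\theta$, output $p=q^2$. This is correct, because
$$z_j(p)=\mu(1-1/p_j)-G_j(q)/q_j\le\mu+3\theta/a=\varepsilon.$$

Otherwise $\|G(q)\|\ge\theta$. Then $\|q-q^*\|\ge\theta/L$, so $G(q)\cdot(q-q^*)\ge\beta$. Since $\|G(q)\|\le LD$, every $y\in C$ satisfies
$$\hat G\cdot(q-y)\ge\beta-LDr-\tau D=\beta/2>0.$$
So $\hat G$ separates $q$ from $C$. A query outside $K$ is separated by a face of $K$.

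*Step 3: termination.* As long as it receives such cuts, the finite-precision central-cut ellipsoid method [GLS88, §3.2] encloses $C$ in an ellipsoid of any prescribed volume $v$, in time polynomial in the data and $\log(1/v)$. For $v<(r/m)^m$ no such ellipsoid exists. So a solution is output in polynomial time. ∎

**Corollary 12.** *Suppose utilities are separable, with*
$$u_{ij}'(x)=a_{ij}(x+b_{ij})^{-\gamma_{ij}},\qquad a_{ij},b_{ij}\ge0,\qquad0<\gamma_{ij}\le2,$$
*and every agent has some $a_{ij}>0$. Let all data be rational, with exponents in unary as in [CPY17]. Then an $\varepsilon$-approximate equilibrium can be computed in time polynomial in the input length and $\log(1/\varepsilon)$.*

**Proof.** The utilities are admissible, so (M) holds. It remains to check efficient computability.

Fix an agent, ignore goods with $a_j=0$, and put $\sigma_j=1/\gamma_j\ge1/2$. Her demand is
$$x_j=\bigl[(a_je^{\ell}/p_j)^{\sigma_j}-b_j\bigr]_+,$$
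where $\ell=\ell(p)$ is the unique number that makes her spending equal to her income $w$.

Suppose $\|\log p'-\log p\|_\infty\le\delta$. Replacing $(p,\ell)$ by $(p',\ell+5\delta)$ multiplies each $x_j$ by at least $e^{2\delta}$. Spending becomes at least $e^\delta w\ge w'$, so $\ell(p')\le\ell(p)+5\delta$. By symmetry, $|\ell(p')-\ell(p)|\le5\delta$.

Hence $\log(x_j+b_j)$ is $6\sigma_j$-Lipschitz in $\log p$. Together with $x_j\le w/p_j$, this gives the required bounds.

Some good has $w/(mp_j)\le x_j\le w/p_j$, which confines $\ell$ to a known interval of polynomial length. Bisection on $\ell$ matches spending to $w$ to any requested precision in polynomial time. All $x_j$ are nondecreasing in $\ell$, so the error in $p_jx_j$ is at most the error in total spending. ∎

Taking $b_{ij}=0$ and $\gamma_{ij}=1-\rho_i$ gives CES utilities. Combined with [CPY17], this classifies CES exchange markets by the set $R\subset(-\infty,1)$ of rational exponents that traders may use. Approximate equilibrium is computable in polynomial time if $R\subset[-1,1)$, and is PPAD-hard otherwise.

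## 7. Scope

The results concern complete markets. Theorem 8 concerns equilibria with positive prices; positivity is automatic in Theorem 1. Theorems 9 and 10 give no convergence rates. I do not prove that the proportional-response bidding rule itself converges for risk aversion between 1 and 2.
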